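\documentclass{amsart}
\usepackage{amssymb,mathtools,enumerate}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\h}{\mathbb H}
\newcommand{\nte}{\mathbf e}
\newcommand{\hgt}{\mathsf y}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\mf}[1]{\mathfrak #1}
\newcommand{\Lc}{L^2_{\mathrm{cusp}}}

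\begin{document}

\title[Twists without cusp forms]{Twists without cusp forms for nonuniform lattices in $\SL_2(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any nonuniform lattice in $G=\SL_2(\C)$ that contains $-1$. We construct a finite-dimensional unitary representation $\chi$ of $\Gamma$ which has no cusp forms of any type, so that the twisted Eisenstein series account for all of $L^2(\Gamma\backslash G,\chi)$. We also construct twists that are trivial on the center and have no Maass cusp forms. This establishes, for twists, the disappearance of cusp forms predicted by Phillips and Sarnak in a setting where the lattice is rigid.
\end{abstract}

\maketitle

\section{Introduction}

Eisenstein series twisted by a unitary representation of a lattice go back to Selberg. Deitmar and Monheim \cite{DM} introduced non-unitary twists, and Fedosova and Pohl \cite{FP} treated all twists with non-expanding cusp monodromy, that is, those for which parabolic elements act with eigenvalues of modulus $1$. The purpose of these series is to describe the non-cuspidal part of the automorphic spectrum. How large this part can be is a basic question already for unitary twists, and it is the subject of this article.

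Let $G=\SL_2(\C)$, let $\Gamma$ be a nonuniform lattice in $G$, and let $\chi$ be a unitary representation of $\Gamma$ on a finite-dimensional space $V$. The group $G$ acts by right translations on the space $L^2(\Gamma\backslash G,\chi)$ of square-integrable functions $f\colon G\to V$ with $f(\gamma g)=\chi(\gamma)f(g)$. For a cusp $\mf c$ let $\Lambda_{\mf c}$ be the group of unipotent elements of $\Gamma$ that fix it. The twist $\chi$ is \emph{singular} at $\mf c$ if $\Lambda_{\mf c}$ fixes a nonzero vector of $V$. The singular cusps give rise to Eisenstein series. Their wave packets and residues span the orthogonal complement of the cuspidal subspace $\Lc(\Gamma\backslash G,\chi)$, which is a discrete sum of irreducible representations \cite{GGP,La}. The spherical summands correspond to the Maass cusp forms, for which we refer to \cite{Fr}.

If $\chi$ is nowhere singular, then the whole spectrum is cuspidal. For congruence subgroups and the trivial twist, the Maass cusp forms are still numerous enough to satisfy Weyl's law \cite{Re}. For Fuchsian groups, Phillips and Sarnak predicted that this abundance is an arithmetic phenomenon, and that cusp forms disappear under a generic deformation of the group \cite{PS85} or of a character \cite{PS94}; see \cite{Mu} for a survey. The theorems in this direction in \cite{PS94,Wo,Luo} rest on hypotheses about eigenvalue multiplicities. Hillairet and Judge \cite{HJ} obtained an unconditional result for the Neumann problem on generic hyperbolic triangles with one cusp.

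These works concern dimension two. In dimension three, Mostow--Prasad rigidity forbids deforming $\Gamma$. We know of no earlier example of a lattice and a twist whose Maass cusp forms were shown to be absent, or even to violate Weyl's law. Our first main result shows that such twists exist for every lattice, and that one can remove the cusp forms of all types at once.

\begin{thmA}
Let $\Gamma$ be a nonuniform lattice in $G=\SL_2(\C)$ with $-1\in\Gamma$.
\begin{enumerate}[{\rm (i)}]
\item There is an irreducible finite-dimensional unitary representation $\chi$ of $\Gamma$, with $\chi(-1)=-1$, such that
\[
\Lc(\Gamma\backslash G,\chi)=0.
\]
In fact, $L^2(\Gamma\backslash G,\chi)$ has no irreducible subrepresentation.
\item There is an irreducible finite-dimensional unitary representation $\chi$ of $\Gamma/\{\pm1\}$ such that every irreducible subrepresentation of $\Lc(\Gamma\backslash G,\chi)$ is cohomological. In particular, $\chi$ has no Maass cusp forms.
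\end{enumerate}
\end{thmA}

The cohomological representations form a countable set, recalled in Section~\ref{sec:rep}. Theorem~A covers the Bianchi groups $\SL_2(\mc O_d)$ as well as all non-arithmetic nonuniform lattices. Part (i) has no counterpart for $\SL_2(\R)$, where Riemann--Roch provides holomorphic cusp forms of large weight for every twist.

The twists in Theorem~A come from generic members of two-parameter families. In the following criterion we identify $\Lambda_{\mf b}$ with a lattice in $\R^2$.

\begin{thmB}
Suppose that $-1\in\Gamma$ and that $\Gamma/\{\pm1\}$ is torsion-free. Let $\mf a,\mf b$ be distinct cusps, let $r\colon\Gamma\to\Lambda_{\mf b}$ be a homomorphism which is the identity on $\Lambda_{\mf b}$, and let $\rho$ be an irreducible finite-dimensional unitary representation of $\Gamma$. For $\alpha\in\R^2$ set
\[
\chi_\alpha(\gamma)\coloneqq e^{2\pi i\,\alpha\cdot r(\gamma)}\rho(\gamma),
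\]
and let $\Sigma_{\mf c}$ be the set of $\alpha$ for which $\chi_\alpha$ is singular at $\mf c$. Assume that
\begin{enumerate}[{\rm (a)}]
\item $r$ vanishes on $\Lambda_{\mf a}$, and $\rho$ is singular at $\mf a$,
\item the restriction of $\rho$ to $\Lambda_{\mf b}$ is multiplicity-free,
\item for every cusp $\mf c\ne\mf a,\mf b$, the set $\Sigma_{\mf c}$ is discrete and disjoint from $\Sigma_{\mf b}$.
\end{enumerate}
Then, for all $\alpha$ outside a meagre null set, every irreducible subrepresentation of $\Lc(\Gamma\backslash G,\chi_\alpha)$ is cohomological.
\end{thmB}

For some manifolds characters suffice, and then there is a consequence for the untwisted spectrum. Recall that chain links with at least five components are hyperbolic \cite{NR}.

\begin{corC}
Let $X$ be the complement of a chain link with $n\ge6$ components, and let $\mc T$ be the torus of unitary characters of $\pi_1(X)$ that are trivial on one given cusp group. Then almost every $\chi\in\mc T$ has no Maass cusp forms. Let $X_q\to X$ be the abelian cover defined by the $q$-torsion of $\mc T$. For every $T>0$, the number of Maass cusp forms on $X_q$ with eigenvalue at most $T$ is $o(\vol X_q)$ as $q\to\infty$.
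\end{corC}

The idea behind Theorem~B is as follows. A cusp form that persists under the deformation has a nonzero Fourier mode at $\mf b$, and we move $\alpha$ until the frequency of this mode tends to zero. The constant term at $\mf a$ vanishes, which is one condition more than a well-posed problem needs. We can therefore drop the requirement that the chosen mode decays. The resulting problem is holomorphic in $\alpha$ across frequency zero, whereas the $K$-Bessel function that describes the decaying mode is ramified there. A loop around frequency zero, through twists with \emph{expanding} cusp monodromy, then gives a contradiction. No information on multiplicities is needed. Theorem~A follows from Theorem~B by means of Wise's virtual specialness theorem, hyperbolic Dehn surgery, and the cuspidal representations of $\PGL_2(\F_p)$.

Several ingredients are taken from earlier work. The truncation of constant terms is due to Lax and Phillips \cite{LP} and Colin de Verdi\`ere \cite{CdV}. The strategy of following a persistent analytic eigenvalue branch into a singular limit is that of \cite{PS94,Wo,HJ}. Cusps that open as a character varies were studied in \cite{Se,PS94,BFM}. Analytic continuation in the twist is a theme of \cite{Br}, and Fourier expansions with complex frequencies, including the branching of the Bessel functions, were developed in \cite{FPR}.

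Our method needs a continuous family of twists. It does not produce a lattice whose \emph{untwisted} cusp forms violate Weyl's law, and we do not know whether the cohomological representations can be removed in Theorem~A(ii).

Section~\ref{sec:prelims} below collects the background. Theorem~B is proved in Section~\ref{sec:B}, and Theorem~A and Corollary~C in Section~\ref{sec:A}. The appendix contains the proof of a lemma on Fourier modes.

\section{Preliminaries and notation}\label{sec:prelims}

\subsection{Hyperbolic space and cusps}
For $x\in\R^2$ and $y>0$ let
\[
n(x)\coloneqq\begin{pmatrix}1&x_1-ix_2\\0&1\end{pmatrix},\qquad a(y)\coloneqq\diag(y^{1/2},y^{-1/2}).
\]
Then $(x,y)\mapsto n(x)a(y)$ gives the upper half-space coordinates on $\h=G/\SU(2)$. We write $\vartheta\coloneqq y\partial_y$ and $\nte(t)\coloneqq e^{2\pi it}$.

Until the end of Section~\ref{sec:B}, the lattice $\Gamma$ is as in Theorem~B, and $X\coloneqq\Gamma\backslash\h$. For each cusp $\mf c$ we fix $\sigma_{\mf c}\in G$ such that $\sigma_{\mf c}.\infty$ represents $\mf c$. This provides coordinates $(x,y)$ at $\mf c$ and identifies $\Lambda_{\mf c}$ with a lattice in $\R^2$. We scale so that the cusp regions $y\ge\frac12$ are embedded in $X$ and pairwise disjoint. Let $X_1$ be the complement of the regions $y>1$. Let $\hgt$ be the function that equals $1$ on $X_1$ and $y$ elsewhere.

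\subsection{Representations and cusp forms}\label{sec:rep}
For $k\in\frac12\N_0$ let $(\tau_k,W_k)$ be the irreducible representation of $\SU(2)$ of dimension $2k+1$. Let $p_1,p_2,p_3$ be one half times the Pauli matrices, and $J_j\coloneqq\tau_k(p_j)$. The $J_j$ are Hermitian, and $[J_1,J_2]=iJ_3$. We fix an orthonormal basis $e_{-k},\dots,e_k$ of $W_k$ with $J_3e_m=me_m$.

We consider functions $f\colon G\to V\otimes W_k$ with $f(g\kappa)=\tau_k(\kappa)^{-1}f(g)$ for $\kappa\in\SU(2)$. With $p_j$ acting by right differentiation, set
\[
\Delta\coloneqq-\sum_jp_j^2=\nabla^*\nabla,\qquad D\coloneqq-i\sum_jJ_jp_j .
\]
These operators are formally symmetric. They commute with each other and with left translations. In the coordinates $(x,y)$,
\begin{align*}
\Delta&=-\vartheta^2+2\vartheta-(y\partial_1+iJ_2)^2-(y\partial_2-iJ_1)^2,\\
D&=-i\big(J_3(\vartheta-1)+yJ_1\partial_1+yJ_2\partial_2\big).
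\end{align*}
We say that $f$ is \emph{of type $(k,\nu)$} if
\begin{equation}\label{type}
\Delta f=(1+k-\nu^2)f,\qquad Df=-ik\nu f .
\end{equation}
For instance, $\Phi_\nu^\pm(n(x)a(y)\kappa)\coloneqq y^{1+\nu}\tau_k(\kappa)^{-1}e_{\pm k}$ is of type $(k,\pm\nu)$.

Let $\pi_{k,\nu}$ be the principal series representation that contains the components of $\Phi^+_\nu$. The nontrivial irreducible unitary representations of $G$ are the $\pi_{k,\nu}$ with $\nu\in i\R$ and the $\pi_{0,\nu}$ with $0<\nu<1$ \cite[Theorem~16.2]{Kn}. We call $\pi_{k,\nu}$, and the pair $(k,\nu)$, \emph{cohomological} if
\[
k\in\{1,2,3,\dots\}\quad\text{and}\quad\nu=0 .
\]
These are the infinite-dimensional unitary representations that have relative Lie algebra cohomology with finite-dimensional coefficients \cite{BW}.

The representation $\pi_{k,\nu}$ contains $\tau_k$ exactly once. Hence $\Delta$ and $D$ act on this $\SU(2)$-type by scalars, which can be read off from $\Phi_\nu^+$. So if $\pi_{k,\nu}$ occurs in $\Lc(\Gamma\backslash G,\chi)$, then $\chi$ has a \emph{cusp form of type $(k,\nu)$}. By this we mean a nonzero square-integrable solution of \eqref{type} with $f(\gamma g)=\chi(\gamma)f(g)$ whose constant terms vanish. For any such form $\nu^2$ is real, and $\nu\in i\R$ if $k>0$.

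\subsection{Fourier expansions}
In a cusp $\mf c$, a $\chi$-equivariant function is a sum of \emph{modes}
\[
y\,\nte(\xi\cdot x)\,v\otimes u(y).
\]
Here $u$ has values in $W_k$, and $\chi(l)v=\nte(\xi\cdot l)v$ for all $l\in\Lambda_{\mf c}$. The possible \emph{frequencies} $\xi\in\R^2$ form finitely many cosets of the dual lattice. The modes of frequency zero make up the constant term. With
\[
\eta\coloneqq2\pi y\xi,\qquad U\coloneqq(\eta_1+J_2)^2+(\eta_2-J_1)^2,
\]
the equations \eqref{type} become
\begin{equation}\label{ode}
\vartheta^2u=(U+\nu^2-k)u,\qquad (J_3\vartheta-k\nu)u=-i(\eta_1J_1+\eta_2J_2)u .
\end{equation}
Let $S(\nu,\xi)$ be the space of solutions of \eqref{ode}, and let $u_m$ be the $e_m$-component of $u$. For $\nu^2\in\R$, $u\in S(\nu,\xi)$ and $u'\in S(-\bar\nu,\xi)$, the expression
\[
[u,u']\coloneqq\begin{cases}\langle J_3u,u'\rangle&\text{if }k>0,\\ \langle\vartheta u,u'\rangle-\langle u,\vartheta u'\rangle&\text{if }k=0\end{cases}
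\]
does not depend on $y$. Up to a constant factor, it is the boundary term in Green's formula for $D$ if $k>0$, and for $\Delta$ if $k=0$.

\begin{lemma}\label{lem:ode}
\begin{enumerate}[{\rm (i)}]
\item Let $\xi\ne0$. Then $u\in S(\nu,\xi)$ is determined by $u_k$. If $u$ is bounded as $y\to\infty$, then $u_k$ is a multiple of $y^kK_{\nu-k}(2\pi|\xi|y)$.
\item If $k>0$ and $\nu\notin k+\Z$, then $S(\nu,0)$ is spanned by $y^\nu e_k$ and $y^{-\nu}e_{-k}$.
\item Let $\nu^2\in\R$. If $k>0$, assume that $\nu\in\R\smallsetminus\frac12\Z$, or that $\nu\in i\R$ and $(k,\nu)$ is not cohomological. Then, for every nonzero $u'\in S(-\bar\nu,\xi)$,
\[
\dim\{u\in S(\nu,\xi)\mid[u,u']=0\}\le1 .
\]
\end{enumerate}
\end{lemma}

The proof is given in the appendix. We will also use that, for $j\in\Z$,
\begin{equation}\label{monodromy}
K_\mu(e^{j\pi i}z)=e^{-j\mu\pi i}K_\mu(z)-\pi i\,\frac{\sin(j\mu\pi)}{\sin(\mu\pi)}\,I_\mu(z),
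\end{equation}
where the quotient is understood as a limit if $\mu\in\Z$ \cite[10.34.2]{NIST}.

\subsection{Holomorphic families}

\begin{lemma}\label{lem:family}
Let $\mc A(z)$ be a holomorphic family of bounded operators between Hilbert spaces, each with finite-dimensional kernel and closed range.
\begin{enumerate}[{\rm (i)}]
\item The sets $\{z\mid\dim\ker\mc A(z)\ge j\}$ are analytic.
\item If $z_i\to z$, then every sequence of unit vectors $f_i\in\ker\mc A(z_i)$ has a convergent subsequence.
\item If $z$ ranges over a disc about $0$, then there are finitely many holomorphic functions near $0$ whose values span $\ker\mc A(z)$ for all small $z\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point $z_0$, the block of $\mc A(z)$ that maps $(\ker\mc A(z_0))^\perp$ to the range of $\mc A(z_0)$ is invertible. Its Schur complement is a holomorphic family of maps on the finite-dimensional space $\ker\mc A(z_0)$, whose kernels correspond holomorphically to those of $\mc A(z)$. For this family the claims follow by considering minors and using Cramer's rule.
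\end{proof}

\section{Proof of Theorem~B}\label{sec:B}

We may suppose that $\sigma_{\mf b}=1$. We fix $k$ with $\rho(-1)=(-1)^{2k}$, since no other $k$ can occur. The set
\[
\Omega\coloneqq\R^2\smallsetminus\bigcup_{\mf c\ne\mf a}\Sigma_{\mf c}
\]
is the complement of a closed discrete set, so it is open and connected.

Let $\xi$ be a frequency of $\rho$ at $\mf b$. By (b), the corresponding eigenspace is spanned by a single unit vector $v_\xi$. Thus a $\chi_\alpha$-equivariant function has a single mode of frequency $\xi+\alpha$ at $\mf b$, which we call its \emph{$\xi$-mode}. Its frequency vanishes at
\[
\alpha_0\coloneqq-\xi .
\]
We call $(\nu,\alpha)\in\C\times\Omega$ \emph{exceptional} if $(k,\nu)$ is not cohomological and $\chi_\alpha$ has a cusp form of type $(k,\nu)$ with nonzero $\xi$-mode.

Cusp forms are real-analytic, so each of them has a nonzero mode at $\mf b$. There are only countably many pairs $(k,\xi)$, and $\sigma$-compact null sets are meagre. Hence Theorem~B follows from the next statement.

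\begin{thm}\label{thm:main}
The set $\mc X$ of all $\alpha\in\Omega$ that belong to an exceptional pair is a $\sigma$-compact null set.
\end{thm}

We first construct a problem in which the $\xi$-mode is left free. Proposition~\ref{prop:eis} uses Eisenstein series to show that this problem has no solution in general. Proposition~\ref{prop:bounded} follows exceptional pairs up to $\alpha_0$, and Lemma~\ref{lem:continue} continues them around this point.

\subsection{Two families of operators}
Choose a smooth map $h\colon\h\to\R^2$ with $h(\gamma.z)=h(z)+r(\gamma)$ which, on each cusp region $y\ge\frac12$, is an affine function of $x$ alone. We take $h=x$ at $\mf b$. Multiplication by $\nte(-\alpha\cdot h)$ turns $\chi_\alpha$-equivariant functions into $\rho$-equivariant ones, and we identify the two in this way. The connection becomes
\[
\nabla_\alpha\coloneqq\nabla+2\pi i\,\alpha\cdot dh,\qquad\text{where } |dh|\ll\hgt .
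\]
We write $D_\alpha$ for the corresponding form of $D$.

Let $\mc H$ be the Hilbert space of $\rho$-equivariant $f$ with $\|\nabla f\|^2+\|\hgt f\|^2<\infty$ whose constant term at $\mf a$ vanishes for $y\ge1$. It embeds compactly into $L^2$. For $\alpha\in\C^2$ the sesquilinear form
\[
Q_\alpha(f,g)\coloneqq\langle\nabla_\alpha f,\nabla_{\bar\alpha}g\rangle
\]
is bounded on $\mc H$ and polynomial in $\alpha$. We have $U\ge\frac12|\eta|^2-k(k+1)$. Therefore, if $\alpha$ is real and all frequencies that occur in $f$ above height $1$ have length at least $c>0$, then
\begin{equation}\label{coercive}
\|\hgt f\|^2\ll_c Q_\alpha(f,f)+\|f\|^2 .
\end{equation}

For $f\in\mc H$ let $\mc A(\nu,\alpha)f$ be the triple consisting of
\begin{itemize}
\item the functional $g\mapsto Q_\alpha(f,g)-(1+k-\nu^2)\langle f,g\rangle$ on $\mc H$,
\item the restriction of $(D_\alpha+ik\nu)f$ to $X_1$, as an element of $L^2$,
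\item the constant term of $f$ at $\mf a$, as an element of $L^2([\frac12,1])$.
\end{itemize}
For $\alpha\in\Omega$, estimate \eqref{coercive} shows that the first component is the sum of a coercive and a compact operator. This persists in a complex neighborhood of $\Omega$. There $\mc A$ satisfies the hypotheses of Lemma~\ref{lem:family}. For $\alpha\in\Omega$, the nonzero elements of its kernel are the cusp forms of type $(k,\nu)$.

Now let $\mc H_0\subset\mc H$ consist of the functions whose $\xi$-mode $u$ vanishes for $y\ge1$. Fix $\psi\in C_c^\infty((\frac12,2))$ with $\psi(1)=1$. Let $\mc H_1\subset\mc H$ consist of the functions with $u(y)=\psi(y)u(1)$ for $y\ge1$. Then $\mc H_0$ has finite codimension in $\mc H_1$. We define $\mc B(\nu,\alpha)$ by the same formulas as $\mc A(\nu,\alpha)$, but with
\[
f\in\mc H_1\quad\text{and}\quad g\in\mc H_0 .
\]
By (b) and (c), estimate \eqref{coercive} holds on $\mc H_0$ for $\alpha=\alpha_0$. Hence there is a complex ball $\mc U$ about $\alpha_0$ such that $\mc B$ satisfies the hypotheses of Lemma~\ref{lem:family} on all of $\C\times\mc U$. We choose $\mc U$ so small that its real points other than $\alpha_0$ lie in $\Omega$.

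Finally, for $f\in\mc H$ with $\xi$-mode $u$, let $w_f$ be the restriction of $u_k$ to $[\frac12,1]$. The map $f\mapsto w_f$ from $\mc H$ to $C([\frac12,1])$ is bounded and does not depend on $\alpha$. By Lemma~\ref{lem:ode}(i), a cusp form $f$ has nonzero $\xi$-mode if and only if $w_f\ne0$. By Lemma~\ref{lem:family}(ii), the set of pairs $(\nu,\alpha)$ that admit a unit vector $f\in\ker\mc A(\nu,\alpha)$ with $\|w_f\|\ge1/j$ is closed in $\C\times\Omega$. It follows that $\mc X$ is $\sigma$-compact.

\begin{lemma}\label{lem:free}
Let $\alpha\in\mc U\cap\Omega$.
\begin{enumerate}[{\rm (i)}]
\item Restriction to $X_1$ identifies $\ker\mc B(\nu,\alpha)$ with the space of smooth $\chi_\alpha$-equivariant functions of type $(k,\nu)$ that decay rapidly in all cusps once their $\xi$-mode is subtracted at $\mf b$, and have vanishing constant term at $\mf a$.
\item If $(\nu,\alpha)$ is exceptional, then $w_f\ne0$ for some $f\in\ker\mc B(\nu,\alpha)$. Moreover, for every $f$ in this kernel, $w_f$ is a multiple of
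\[
y^kK_{\nu-k}\big(2\pi|\alpha-\alpha_0|y\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f$ be in the kernel. It solves the first equation of \eqref{type} weakly, except possibly in two places: in its $\xi$-mode for $y\ge1$, and in its constant term at $\mf a$ for $y\ge1$. The latter vanishes for $y\ge\frac12$, so it satisfies the equation. We replace the $\xi$-mode for $y\ge1$ by the solution of the first equation of \eqref{ode} that continues it. The result is an eigenfunction of $\Delta$ on all of $X$, hence real-analytic. So the second equation of \eqref{type} holds everywhere. The other modes are square-integrable and have nonzero frequencies. As usual, this implies that their sum decays rapidly, together with its derivatives. The converse is immediate.

(ii) Let $f'$ be a cusp form of type $(k,\nu)$ with $\xi$-mode $u'\ne0$. By (i) it defines an element of the kernel, which proves the first claim. Let $f$ be any element of the kernel, extended as in (i), and let $u$ be its $\xi$-mode. Note that $S(-\bar\nu,\cdot)=S(\nu,\cdot)$ here. Apply Green's formula to $f$ and $f'$ on $X$ truncated at a large height, and let this height tend to infinity. Only the $\xi$-modes contribute, so $[u,u']=0$. In particular $[u',u']=0$. Lemma~\ref{lem:ode}(iii) gives $u\in\C u'$, and Lemma~\ref{lem:ode}(i) gives the second claim.
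\end{proof}

\subsection{Eisenstein series}

\begin{prop}\label{prop:eis}
For almost every $\alpha\in\mc U\cap\Omega$ there is $\nu$ such that $\mc B(\nu,\alpha)$ is injective.
\end{prop}

\begin{proof}
Let $\nu>k+1$ be real with $2\nu\notin\Z$, and put $\zeta\coloneqq\xi+\alpha\ne0$. Let $\omega\coloneqq\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\phi^\pm(x)\coloneqq\Phi^\pm_\nu(\omega n(x))$. Consider the Jacquet integrals
\[
u^\pm(y)\coloneqq\frac1y\int_{\R^2}\Phi_\nu^\pm\big(\omega n(x)a(y)\big)\nte(-\zeta\cdot x)\,dx=y^{-\nu}\,\widehat{\phi^\pm}(y\zeta).
\]
They belong to $S(\pm\nu,\zeta)$. All derivatives of $\phi^\pm$ are integrable, so $u^\pm$ decays rapidly as $y\to\infty$. Hence $[u^+,u^-]=0$. Equivariance under the diagonal subgroup of $\SU(2)$ shows that the norm of $\widehat{\phi^\pm}$ is radial. Since $\phi^\pm\ne0$, we get $u^\pm\ne0$.

By (a) there is a vector $v\ne0$ that is fixed by $\chi_\alpha(\Lambda_{\mf a})$ for all $\alpha$. The Eisenstein series
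\[
E(g)\coloneqq\sum_{\gamma\in\pm\Lambda_{\mf a}\backslash\Gamma}\chi_\alpha(\gamma)^{-1}v\otimes\Phi^-_\nu(\sigma_{\mf a}^{-1}\gamma g)
\]
converges absolutely since $\nu>1$. It has moderate growth and is of type $(k,-\nu)$. As $\mf a\ne\mf b$, every $\gamma\in\Gamma$ has a Bruhat decomposition
\[
\sigma_{\mf a}^{-1}\gamma=n(x'_\gamma)\diag(c_\gamma^{-1},c_\gamma)\,\omega\,n(x_\gamma).
\]
Unfolding shows that the $\xi$-mode of $E$ is $\vol(\R^2/\Lambda_{\mf b})^{-1}L(\nu,\alpha)\,u^-$, where
\[
L(\nu,\alpha)\coloneqq\sum_{\gamma\in\pm\Lambda_{\mf a}\backslash\Gamma/\Lambda_{\mf b}}\frac{\epsilon_\gamma\,\langle\rho(\gamma)^{-1}v,v_\xi\rangle}{|c_\gamma|^{2+2\nu}}\;\nte\big(\alpha\cdot(x_\gamma-r(\gamma))\big).
\]
Here $\epsilon_\gamma$ has modulus $1$ and does not depend on $\nu$ or $\alpha$.

The boundary point $-x_\gamma$ is $\gamma^{-1}\sigma_{\mf a}.\infty$. So the class of $x_\gamma$ modulo $\Lambda_{\mf b}$ determines the double coset of $\gamma$. Since $r(\gamma)\in\Lambda_{\mf b}$, the vectors $x_\gamma-r(\gamma)$ are distinct for distinct double cosets. Since $\rho$ is irreducible, not all of the numbers $\langle\rho(\gamma)^{-1}v,v_\xi\rangle$ vanish. Only finitely many double cosets have $|c_\gamma|$ below a given bound. Thus the first nonvanishing coefficient of the Dirichlet series $L$ is a nonzero exponential polynomial in $\alpha$. For almost every $\alpha$ we can therefore choose $\nu$ as above with $L(\nu,\alpha)\ne0$.

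For such a pair let $f\in\ker\mc B(\nu,\alpha)$, extended as in Lemma~\ref{lem:free}(i), with $\xi$-mode $u$. Green's formula for $f$ and $E$ gives $[u,u^-]=0$. By Lemma~\ref{lem:ode}(iii), $u$ is a multiple of $u^+$. Hence $f$ is a rapidly decaying eigenfunction of $\Delta=\nabla^*\nabla$ with eigenvalue $1+k-\nu^2<0$, and so $f=0$.
\end{proof}

\subsection{Following cusp forms to frequency zero}
Let $\beta\in\R^2$ be a unit vector, and write $\alpha(t)\coloneqq\alpha_0+t\beta$.

\begin{prop}\label{prop:bounded}
Suppose that $\alpha(t)\in\Omega$ for all $t>0$, and that for uncountably many $t>0$ there is an exceptional pair $(\nu,\alpha(t))$ with $\nu\notin\Q$. Then there is $R>0$ such that, for all but countably many $t\in(0,1]$, there is such a pair with $|\nu|\le R$.
\end{prop}

\begin{proof}
By \eqref{coercive}, the forms $Q_{\alpha(t)}$ on $\mc H$, $t>0$, define a self-adjoint analytic family of type (B) with compact resolvent, acting in the $L^2$-closure of $\mc H$. Such a family has a complete orthonormal system of eigenvectors which, like their eigenvalues, are real-analytic on the whole parameter interval \cite[Theorem~VII.3.9, Remark~VII.4.22]{Ka}.

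For an eigenvalue branch $\lambda$ let $\mc F_\lambda(t)$ be the span of those members of this system whose eigenvalue function is $\lambda$. Outside a countable set of $t$, these spaces are the full eigenspaces. Consider the following property of $t$: there is $f\in\mc F_\lambda(t)$ such that
\begin{itemize}
\item the constant term of $f$ at $\mf a$ vanishes on $[\frac12,1]$,
\item $D_{\alpha(t)}^2f=k^2(\lambda(t)-1-k)f$ in the interior of $X_1$,
\item $w_f\ne0$.
\end{itemize}
It compares the ranks of two real-analytic families of linear maps on a finite-dimensional space. So it holds either for at most countably many $t$ or for all but countably many.

By hypothesis there is a branch $\lambda$ for which the second alternative holds, and for which $1+k-\lambda(t)$ is not the square of a rational number at some $t$. By analyticity the latter is then true for all but countably many $t$. A function $f$ as above is a cuspidal eigenfunction of $\Delta$, and $D$ acts symmetrically on the finite-dimensional space of such eigenfunctions. Hence $f$ is a sum of cusp forms of types $(k,\pm\nu)$, where $\nu^2=1+k-\lambda(t)$. One of them has nonzero $\xi$-mode. It remains to show that $\lambda$ is bounded as $t\to0$.

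Let $t$ be small, and let $f\in\mc F_\lambda(t)$ be a unit vector with $\xi$-mode $u$. Then $\lambda'(t)$ is the derivative of $s\mapsto Q_{\alpha(s)}(f,f)$ at $s=t$. We split this form into the contribution of the $\xi$-mode above height $1$ and the rest. All frequencies occurring in the rest above height $1$ stay away from zero as $t\to0$. So by \eqref{coercive} the rest contributes $O(\lambda+1)$ to $\lambda'$, uniformly in $t$.

The $\xi$-mode contributes a positive constant times
\[
I\coloneqq\int_1^\infty\langle(\partial_tU)u,u\rangle\,\frac{dy}y .
\]
Here $U$ depends only on $\eta=2\pi ty\beta$, so $t\,\partial_tU=\vartheta U$. From $\vartheta^2u=(U+1-\lambda)u$ we obtain
\[
\vartheta\Big(|\vartheta u|^2+\langle(\lambda-1-U)u,u\rangle\Big)=-\langle(\vartheta U)u,u\rangle .
\]
Since $u$ decays rapidly, it follows that
\[
tI=\Big(|\vartheta u|^2+\langle(\lambda-1-U)u,u\rangle\Big)\Big|_{y=1}.
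\]
This is nonnegative as soon as $\lambda$ exceeds a constant that depends only on $k$. Above this constant we thus have $\lambda'\ge-C(\lambda+1)$. Hence $\lambda$ stays bounded as $t$ decreases to $0$.
\end{proof}

\subsection{Monodromy}

\begin{lemma}\label{lem:continue}
Let $z\mapsto\nu(z)$ be holomorphic near $0$, and let $j\ge1$ be an integer. For all sufficiently small $\delta>0$ the following holds. Suppose that $(\nu(z),\alpha(z^j))$ is exceptional for uncountably many $z\in(0,\delta)$. Then there is a holomorphic function $z\mapsto f(z)\in\ker\mc B(\nu(z),\alpha(z^j))$ on $|z|<\delta$ such that
\begin{enumerate}[{\rm (i)}]
\item $w_{f(z)}=0$ for at most countably many $z$,
\item for $z\ne0$, the function $w_{f(z)}$ is a multiple of every branch of
\[
\mc K_z(y)\coloneqq y^kK_{\nu(z)-k}(2\pi z^jy)
\]
that is obtained from $z>0$ by analytic continuation in $0<|z|<\delta$.
\end{enumerate}
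\end{lemma}

\begin{proof}
Choose $\delta$ so small that Lemma~\ref{lem:family}(iii) provides holomorphic functions which span the kernel for $0<|z|<\delta$. By Lemma~\ref{lem:free}(ii), one of them, say $f$, is such that $z\mapsto w_{f(z)}$ does not vanish identically. This gives (i). By the same lemma,
\[
w_{f(z)}(y)\,\mc K_z(y')=w_{f(z)}(y')\,\mc K_z(y)\qquad\big(y,y'\in[\tfrac12,1]\big)
\]
for uncountably many $z\in(0,\delta)$. Both sides are holomorphic on the universal cover of the punctured disc, so they agree there. This gives (ii).
\end{proof}

\begin{prop}\label{prop:fixed}
For each fixed $\nu$, the set $\mc X_\nu$ of all $\alpha$ for which $(\nu,\alpha)$ is exceptional is a null set.
\end{prop}

\begin{proof}
We may assume that $(k,\nu)$ is not cohomological. Then $\alpha\in\Omega$ belongs to $\mc X_\nu$ if and only if the kernel of $\mc A(\nu,\alpha)$ is larger than that of $f\mapsto(\mc A(\nu,\alpha)f,w_f)$. By Lemma~\ref{lem:family}(i) and the connectedness of $\Omega$, the dimensions of both kernels are constant outside a null set. So if $\mc X_\nu$ is not null, it has full measure.

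In that case we can choose $\beta$ such that $\alpha(t)\in\mc X_\nu$ for almost all $t\in\R$. Apply Lemma~\ref{lem:continue} with $j=1$ and constant $\nu$. Pick $t\in(-\delta,0)$ with $\alpha(t)\in\mc X_\nu$ and $w_{f(t)}\ne0$. By Lemma~\ref{lem:continue}, $w_{f(t)}$ is a multiple of $y^kK_{\nu-k}(e^{\pi i}2\pi|t|y)$. By Lemma~\ref{lem:free}(ii), it is a multiple of $y^kK_{\nu-k}(2\pi|t|y)$. These two functions are linearly independent by \eqref{monodromy}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have already seen that $\mc X$ is $\sigma$-compact. Suppose that it has positive measure. By Proposition~\ref{prop:fixed}, so does $\mc X\smallsetminus\bigcup_{\nu\in\Q}\mc X_\nu$. Using polar coordinates about $\alpha_0$ and Proposition~\ref{prop:eis}, we find a direction $\beta$ and $\varepsilon>0$ with the following properties:
\begin{itemize}
\item the hypotheses of Proposition~\ref{prop:bounded} are satisfied,
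\item $\alpha(t)\in\mc U$ for all complex $t$ with $|t|<\varepsilon$,
\item $\mc B(\nu,\alpha(t))$ is injective for some $\nu$ and some $t\in(0,\varepsilon)$.
\end{itemize}
By Lemma~\ref{lem:family}(i),
\[
Z\coloneqq\{(\nu,t)\in\C^2\mid|t|<\varepsilon,\ \ker\mc B(\nu,\alpha(t))\ne0\}
\]
is then a proper analytic subset of $\C\times\{|t|<\varepsilon\}$. By Lemma~\ref{lem:free}(ii) it contains every $(\nu,t)$ with $0<t<\varepsilon$ for which $(\nu,\alpha(t))$ is exceptional.

Let $R$ be as in Proposition~\ref{prop:bounded}. By compactness and Puiseux's theorem, the points of $Z$ with $|\nu|\le R$ and with $t>0$ small lie on finitely many arcs
\[
z\mapsto(\nu(z),z^j),\qquad0<z<\delta .
\]
Here $\nu(\cdot)$ is holomorphic on $|z|<\delta$, and we may take $\delta$ small enough for Lemma~\ref{lem:continue} to apply to each arc. By Proposition~\ref{prop:bounded}, one of the arcs contains uncountably many $z$ for which $(\nu(z),\alpha(z^j))$ is exceptional and $\nu(z)\notin\Q$.

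Let $f$ be given by Lemma~\ref{lem:continue} for this arc, and choose such a $z$ with $w_{f(z)}\ne0$. Put $\mu\coloneqq\nu(z)-k$. Continuing once around $0$, we see that
\[
K_\mu(2\pi z^jy)\quad\text{and}\quad K_\mu\big(e^{2j\pi i}\,2\pi z^jy\big)
\]
are proportional as functions of $y$. By \eqref{monodromy} this forces $\sin(2j\mu\pi)=0$. Hence $\nu(z)\in\Q$, a contradiction.
\end{proof}

\section{Proofs of Theorem~A and Corollary~C}\label{sec:A}

Let $\Gamma$ be as in Theorem~A. If $\chi'$ is a twist of a subgroup $\Gamma'\ni-1$ of finite index and $\chi$ is the induced twist of $\Gamma$, then
\[
L^2(\Gamma\backslash G,\chi)\cong L^2(\Gamma'\backslash G,\chi'),
\]
and the cuspidal subspaces correspond. The conclusions of Theorem~A pass from $\chi$ to its irreducible constituents. So we are free to replace $\Gamma$ by such a subgroup. The next two lemmas provide the data needed for Theorem~B.

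\begin{lemma}\label{lem:retract}
After passing to a subgroup of finite index, we have $\Gamma=\Gamma^0\times\{\pm1\}$ with $\Gamma^0$ torsion-free, and there are distinct cusps $\mf a,\mf b$ and retractions
\[
r'\colon\Gamma\to\Lambda_{\mf a},\qquad r\colon\Gamma\to\Lambda_{\mf b}
\]
such that $r$ vanishes on $\Lambda_{\mf a}$.
\end{lemma}

\begin{proof}
By Selberg's lemma, $\Gamma$ has a torsion-free subgroup $\Gamma^0$ of finite index. Take two distinct cuspidal points, and unipotent subgroups $P_1,P_2$ of finite index in their stabilizers in $\Gamma^0$. If these are deep enough, Klein's combination theorem shows that they generate a geometrically finite free product $H=P_1*P_2$.

Every geometrically finite subgroup of the fundamental group of a cusped hyperbolic $3$-manifold of finite volume is a retract of a subgroup of finite index. This follows from Wise's theorem that these groups are virtually compact special \cite{Wi}, together with \cite[Theorem~1.3]{CDW}; see also \cite{AFW}. We may therefore assume that $\Gamma^0$ retracts onto $H$, and we replace $\Gamma$ by $\Gamma^0\times\{\pm1\}$.

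Let $\gamma\in\Gamma^0$ fix the $i$-th point. Then $\gamma$ commutes with $P_i$ and has a positive power in $P_i$. Its image $\gamma'$ under the retraction centralizes $P_i$ in $H$, so $\gamma'\in P_i$. The elements $\gamma$ and $\gamma'$ have equal powers in a torsion-free abelian group, so $\gamma=\gamma'$. Thus $P_1=\Lambda_{\mf a}$ and $P_2=\Lambda_{\mf b}$ are full cusp groups. Composing the retraction with the projections $H\to P_i$ gives $r'$ and $r$. The cusps are distinct, because $r$ kills one of these groups and not the other.
\end{proof}

\begin{lemma}\label{lem:rho}
In the situation of Lemma~\ref{lem:retract}, and for either sign, there is an irreducible representation $\rho$ with finite image and $\rho(-1)=\pm1$ that satisfies the hypotheses {\rm (a)}--{\rm (c)} of Theorem~B.
\end{lemma}

\begin{proof}
Call a cusp $\mf c\ne\mf a,\mf b$ \emph{of the first kind} if $r$ is injective on $\Lambda_{\mf c}$, and \emph{of the second kind} otherwise. In the second case fix a nontrivial $l_{\mf c}\in\Lambda_{\mf c}$ with $r(l_{\mf c})=0$.

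We fill $\mf a$ and all cusps of the first kind along long slopes. By Thurston's hyperbolic Dehn surgery theorem \cite[Theorem~5.8.2]{Th}, the result is again hyperbolic of finite volume. Its holonomy gives a homomorphism $\Gamma\to\PSL_2(\C)$ with the following properties. It maps the group of each filled cusp onto a cyclic loxodromic group, and it maps the other cusp groups injectively onto parabolic groups. By rigidity we may assume that it is defined over a number field \cite[Chapter~3]{MR}.

We reduce modulo a prime above a large rational prime $p$ that splits completely in this field. This yields a homomorphism $\varrho\colon\Gamma\to\PGL_2(\F_p)$ such that
\begin{itemize}
\item $\varrho(\Lambda_{\mf c})$ has order prime to $p$ for every filled cusp $\mf c$, because a loxodromic generator keeps distinct eigenvalues modulo almost all primes,
\item $\varrho(\Lambda_{\mf b})$ is a Sylow $p$-subgroup,
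\item $\varrho(l_{\mf c})$ has order $p$ for every cusp of the second kind.
\end{itemize}
We also take $p$ prime to $2$ and to the indices $[\Lambda_{\mf b}:r(\Lambda_{\mf c})]$ for the cusps of the first kind.

Let $\Pi$ be a cuspidal representation of $\PGL_2(\F_p)$. It has dimension $p-1$, and its restriction to a Sylow $p$-subgroup is the sum of the $p-1$ nontrivial characters \cite{Pi}. Let $\rho_0$ be an irreducible constituent of $\Pi\circ\varrho$, multiplied by the character of $\Gamma/\Gamma^0$ that has the prescribed sign. Choose a character $\theta$ of $\Lambda_{\mf a}$ that occurs in $\rho_0$. Its order is prime to $p$. Set
\[
\rho\coloneqq(\theta\circ r')^{-1}\otimes\rho_0 .
\]
Then (a) and (b) hold.

To verify (c), note that the characters of $\Lambda_{\mf b}$ occurring in $\rho$ have order divisible by $p$. So for $\alpha\in\Sigma_{\mf b}$, the character $l\mapsto\nte(\alpha\cdot l)$ of $\Lambda_{\mf b}$ has order divisible by $p$.

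Let $\mf c$ be of the first kind. Then $\Sigma_{\mf c}$ is discrete, and the characters of $\Lambda_{\mf c}$ occurring in $\rho$ have order prime to $p$. For $\alpha\in\Sigma_{\mf c}$, the character $l\mapsto\nte(\alpha\cdot l)$ therefore has order prime to $p$ on $r(\Lambda_{\mf c})$, and hence on $\Lambda_{\mf b}$. Thus $\Sigma_{\mf c}\cap\Sigma_{\mf b}=\emptyset$.

Let $\mf c$ be of the second kind. Then all eigenvalues of $\chi_\alpha(l_{\mf c})=\rho(l_{\mf c})$ have order divisible by $p$. Thus $\Sigma_{\mf c}=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Apply Theorem~B to the data of Lemmas~\ref{lem:retract} and~\ref{lem:rho}, and take $\alpha$ outside the null set. For $\rho(-1)=1$ this gives (ii).

Let $\rho(-1)=-1$. An irreducible subrepresentation of $L^2(\Gamma\backslash G,\chi_\alpha)$ is then of the form $\pi_{k,\nu}$ with $k\in\frac12+\N_0$ and $\nu\in i\R$. In particular it is not cohomological. By Lemma~\ref{lem:ode}(ii), the constant terms of the associated function of type $(k,\nu)$ have norm equal to a constant times $y$. They are square-integrable with respect to $y^{-3}dy$ only if they vanish. So this function would be a cusp form of a type that is not cohomological, which Theorem~\ref{thm:main} excludes for our $\alpha$. This gives (i).
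\end{proof}

\begin{remark}
Let $\rho(-1)=-1$, and let $C$ be a compact set of parameters $(k,\nu)$. By Lemma~\ref{lem:family}(ii), the $\alpha\in\Omega$ that carry a cusp form with parameters in $C$ form a closed null subset of $\Omega$. Its complement contains points for which $\chi_\alpha$ has finite image. So $\Gamma$ has twists of finite image, and of dimension independent of $C$, that have no cusp forms with parameters in $C$.
\end{remark}

\begin{proof}[Proof of Corollary~C]
Number the components cyclically by $0,\dots,n-1$, with the given cusp $\mf a$ in position $0$. Let $\Lambda_i$ be the cusp groups and $\mu_i$ the meridians. The $i$-th longitude is homologous to $\pm\mu_{i-1}\pm\mu_{i+1}$. Hence $A\coloneqq H_1(X,\Z)/\Lambda_0$ is free with basis $\mu_1,\dots,\mu_{n-2}$, and $\mc T$ is its dual. For each $i\ne0$, the group $\Lambda_i$ maps isomorphically onto a direct summand of $A$.

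Let $\mf b$ be the cusp in position $3$, and let $r$ be a projection of $A$ onto $\Lambda_3$. It defines a two-dimensional subtorus $\mc T'$ of $\mc T$. Let $\mc T_i\subset\mc T$ be the subtorus of characters that are trivial on $\Lambda_i$. For $i\ne0$ it has codimension $2$. Since $n\ge6$, the group $\Lambda_3=\langle\mu_3,\mu_2\pm\mu_4\rangle$ contains no $\mu_i$ with $i\ne0,3$. So for these $i$, the intersection $\mc T_i\cap\mc T_3$ has codimension at least $3$.

It follows that, for almost every $\rho\in\mc T$, the coset $\rho\mc T'$ meets each of these $\mc T_i$ in a finite set and misses $\mc T_i\cap\mc T_3$. This is hypothesis (c), while (a) and (b) are clear. The compactness argument of Section~\ref{sec:B} applies verbatim with $\mc T$ as parameter space. It shows that the characters which have a Maass cusp form with eigenvalue at most $T$ form, together with the $\mc T_i$ for $i\ne0$, a compact set $\mc Y_T$. By Theorem~B and Fubini's theorem, $\mc Y_T$ is a null set. This proves the first claim.

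Let $N(\chi)$ be the number of Maass cusp forms for $\chi$ with eigenvalue at most $T$. The number to be estimated is the sum of $N(\chi)$ over the $q^{n-2}$ points of $q$-torsion in $\mc T$. We use Neumann bracketing at height $1$. The compact part contributes $O_T(1)$. A mode of frequency $\xi\ne0$ contributes nothing if $4\pi^2|\xi|^2>T$, and $O_T(1+\log^+|\xi|^{-1})$ otherwise. Hence
\[
N(\chi)\ll_T1+\sum_{i\ne0}\log^+\frac1{\delta_i(\chi)},
\]
where $\delta_i(\chi)$ is the least length of a nonzero frequency at the $i$-th cusp.

Since $\Lambda_i$ is a direct summand, the restrictions of the $q$-torsion points to $\Lambda_i$ are uniformly distributed among the $q$-torsion characters of $\Lambda_i$. So the mean square of $N$ over the $q$-torsion points is bounded independently of $q$. The proportion of these points that lie in the compact null set $\mc Y_T$ tends to zero. By the Cauchy--Schwarz inequality, the sum is $o(q^{n-2})=o(\vol X_q)$.
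\end{proof}

\appendix
\section{}

We prove Lemma~\ref{lem:ode}. Put $J_\pm\coloneqq J_1\pm iJ_2$ and $\eta_\pm\coloneqq\eta_1\pm i\eta_2$. Then \eqref{ode} reads
\begin{align}
\vartheta^2u&=\big(\nu^2+k^2-J_3^2+|\eta|^2-i\eta_-J_++i\eta_+J_-\big)u,\label{A1}\\
(J_3\vartheta-k\nu)u&=-\tfrac i2(\eta_-J_++\eta_+J_-)u.\label{A2}
\end{align}

\begin{proof}[Proof of Lemma~\ref{lem:ode}]
(i) For $m>-k$, the vector $J_+e_{m-1}$ is a nonzero multiple of $e_m$. Since $\eta_-\ne0$, the $m$-th component of \eqref{A2} expresses $u_{m-1}$ in terms of $u_m$ and $u_{m+1}$, where $u_{k+1}\coloneqq0$. So $u_k$ determines $u$. The top component of \eqref{A2} is $-i\eta_-(J_+u)_k=2k(\vartheta-\nu)u_k$. Inserting it into \eqref{A1} gives
\[
(\vartheta-k)^2u_k=\big((\nu-k)^2+|\eta|^2\big)u_k .
\]
Thus $y^{-k}u_k$ solves the modified Bessel equation of index $\nu-k$ in the variable $2\pi|\xi|y$. The solutions that do not grow exponentially are the multiples of $K_{\nu-k}$.

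(ii) For $\xi=0$ the components decouple:
\[
m\,\vartheta u_m=k\nu\,u_m,\qquad\vartheta^2u_m=(\nu^2+k^2-m^2)u_m .
\]
If $m=0$ occurs, then $k\in\Z$, so $\nu\ne0$ and $u_0=0$. If $m\ne0$ and $u_m\ne0$, then $u_m$ is a multiple of $y^{k\nu/m}$ and $(k^2-m^2)(\nu^2-m^2)=0$. Since $\nu\notin k+\Z$, this leaves $m=\pm k$.

(iii) For $k=0$ the pairing is the Wronskian of a scalar equation with real coefficients, and the claim is clear. Let $k>0$. The assumptions imply that $\nu\notin k+\Z$, and that $2\nu\in\Z$ only if $\nu=0$.

Equation \eqref{A1} has a regular singular point at $y=0$. So $u\in S(\nu,\xi)$ is a finite sum of convergent series
\[
y^\mu\sum_{j\ge0}y^jP_j(\log y),
\]
with polynomials $P_j$ of bounded degree, $P_0\ne0$, and exponents $\mu$ that are distinct modulo $\Z$. Each of these series solves \eqref{A1} and \eqref{A2} by itself, and its leading term belongs to $S(\nu,0)$. By (ii), the sum of the leading terms is
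\[
Ay^\nu e_k+By^{-\nu}e_{-k},
\]
and the linear map $u\mapsto(A,B)$ is injective. Similarly, $u'$ has leading terms $A'y^{-\bar\nu}e_k+B'y^{\bar\nu}e_{-k}$ with $(A',B')\ne0$. The constant $[u,u']$ is the coefficient of $y^0$ in the expansion of $\langle J_3u,u'\rangle$. Hence
\[
[u,u']=k\big(A\overline{A'}-B\overline{B'}\big).
\]
The condition $[u,u']=0$ therefore confines $(A,B)$ to a line.
\end{proof}

\end{document}
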